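# Percolation Hamiltonians in Arbitrary Dimension: Localization above the Classical Threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in every dimension $d\ge2$, and in particular for $d=3$, the adjacency operator of bond percolation on $\mathbb Z^d$ has a complete set of exponentially decaying eigenfunctions for all $p$ in an interval extending strictly above $p_c$. The quantum percolation threshold is therefore strictly larger than the classical one. The proof uses percolation theory to enclose each point by a barrier made of long one-dimensional pieces of the cluster. It also uses a multi-scale analysis that needs no Wegner estimate. No hypothesis on the critical behavior is made.

Key-Words: quantum percolation, random operators, localization.

## 1. Introduction

In the quantum percolation model of de Gennes, Lafore and Millot [GLM], an electron hops along the open edges of a randomly diluted lattice. A classical particle can escape to infinity as soon as $p>p_c$. Interference is expected to keep the electron localized up to a second threshold $p_q>p_c$, and numerical work in three dimensions supports this (see [SF]).

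There are few rigorous results. The infinite cluster carries finitely supported eigenfunctions [KE, CCFST, V], but these do not determine the spectral type. The lack of a proof of localization above $p_c$ is pointed out in [AV]. The closest result is due to Becker and Oltman [BO], who exclude absolutely continuous spectrum slightly above $p_c$ on regular trees. They use the resolvent recursion of the tree and do not obtain point spectrum.

In this paper we prove that $p_q>p_c$ on $\mathbb Z^d$ for every $d\ge2$, with exponential localization at all energies. We start from the idea of Combes and Hislop [CH] for random Landau Hamiltonians. There, percolation theory provides closed ribbons that the electron can cross only by tunneling, and this starts a multi-scale analysis at arbitrary disorder.

Our model has no classically forbidden region. The ribbons are replaced by *wires*, which are long pieces of a cluster attached to the rest by two edges. A wire is nearly opaque at every energy. An enhancement argument of Aizenman–Grimmett type [AG] shows that cutting the wires breaks the critical clusters into small cells.

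Two difficulties remain. First, the wires must be long compared with the logarithm of the size of a cell. This requires a rate of decay for the critical one-arm probability. That probability is now known to tend to zero [O1, O2], but we know of no published rate that suffices for $3\le d\le10$, so we prove one.

Second, the density of states has a dense set of atoms and unique continuation fails. The methods developed for Bernoulli potentials [BK, DS, LZ, LLZ], which Li [L] combined with percolation at large disorder, are therefore unavailable. From these papers and from Imbrie [I] we take the principle that a local change of the disorder removes one resonance. We apply it only to resonances that reach the boundary of a box.

The results are stated in section 2. Section 3 contains the estimate that replaces Wegner's. The percolation arguments and the initial decay estimate occupy section 4, and section 5 completes the proof. Two probabilistic inequalities are proved in the appendix.

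## 2. The Model and the Main Results

Each nearest-neighbor edge of $\mathbb Z^d$ is open with probability $p$, independently of the others. The Hamiltonian on $\ell^2(\mathbb Z^d)$ is
$$(H\psi)(x)=\sum_{y:\ xy\text{ open}}\psi(y).$$
Its spectrum lies in $\mathcal I=[-2d,2d]$. Distances are measured in the maximum norm. We write $\Lambda_r(x)=\{y:|y-x|\le r\}$, $\Lambda_r=\Lambda_r(0)$ and $\theta_r=\mathbb P_{p_c}(0\leftrightarrow\partial\Lambda_r)$.

**Theorem 2.1.** *For every $d\ge2$ there is $p_1>p_c$ such that, for each $p<p_1$, the operator $H$ almost surely has an orthonormal basis of exponentially decaying eigenfunctions.*

**Corollary 2.1.** *Let $p_q$ be the infimum of those $p$ for which $H$ has continuous spectrum with positive probability. Then $p_q>p_c$.*

We make two remarks. Some eigenvalues have infinite multiplicity, so decay can be asserted only for a basis. Also, we do not decide whether $p_q=1$ when $d=2$, which would be the analogue of the theorem of [O3] for uniformly distributed potentials.

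The percolation input is the following bound. It is far weaker than the conjectured power law.

**Proposition 2.1.** *For every $d\ge2$ there is $c>0$ such that $\theta_n\le\exp(-c(\log n)^{1/4})$ for large $n$.*

We end this section with an elementary lemma. All functions are real, and $\psi$ is a *solution on* $B$ if $(H-E)\psi=0$ on $B$. Let $B^+$ consist of $B$ and its neighbors along open edges. For finite $B$, let $\mathcal H(B)$ be the span of the eigenfunctions of $H$ supported in $B$, and let $P_B$ be the projection onto it. This projection commutes with $H$, and the eigenvalues of $H$ on $\mathcal H(B)$ are algebraic.

**Lemma 2.1.** *Let $|B|\le n$, $E\in\mathcal I$ and $U=e^{Cn^2}$, with $C=C(d)$ large.*

1. *If $u\in\ell^2(B)\ominus\mathcal H(B)$, then $\|u\|\le U\|(H-E)u\|$.*
2. *If $g\in\ell^2(B)\ominus\mathcal H(B)$, there is $u\perp\mathcal H(B)$, supported in $B^+$, with $(H-E)u=g$ on $B$ and $\|u\|\le U\|g\|$.*
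3. *If $E$ is transcendental and $g\in\ell^2(B)$, there is $u$, supported in $B^+$, with $(H-E)u=g$ on $B$ and $\|u1_{B^c}\|+\|(H-E)u\|\le U\|g\|$.*

*Proof.* Put $H_B=1_BH1_B$, $T=1_{B^c}H1_B$ and $O=\sum_{k<n}H_B^kT^*TH_B^k$. The kernel of $O$ is the largest $H$-invariant subspace of $\ell^2(B)$, which is $\mathcal H(B)$. Since $O$ is a nonnegative integer matrix, the product of its nonzero eigenvalues is at least one. As $\|O\|\le n(2d)^{2n}$, each of them is at least $e^{-Cn^2}$. Together with $\|TH_B^ku\|\le C^n\|(H-E)u\|$, this gives (1).

For (2), solve $1_B(H-E)^2v=g$ in $\ell^2(B)\ominus\mathcal H(B)$ and take $u=(H-E)v$. Then $\|u\|^2=\langle v,g\rangle\le U\|u\|\|g\|$. For (3), apply (2) to $g-P_Bg$ and add $(H-E)^{-1}P_Bg\in\mathcal H(B)$. ∎

## 3. A Substitute for the Wegner Estimate

In this section $E\in\mathcal I$ is transcendental and $p\in[p_c,3/4]$. All estimates are uniform in both. Let $\ell$ be a large integer, let $\ell^{-1/2}\le\mu\le1$, and put
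$$\rho=\ell^{1/(5d)},\qquad L=\ell^\alpha,\qquad\alpha=5d(3d+10).$$
The letter $U$ now denotes quantities of the form $\exp(C\ell^{2/5})$.

Given $S\subset\mathbb Z^d$, link two vertices of $S^c$ if an open path of length at most two joins them. The resulting components are the *$S$-islands*. Let $I$ be an island of diameter at most $\rho$, let $\psi$ be any function, and put $f=(H-E)\psi$. Lemma 2.1(1) gives
$$\|(1_I-P_I)\psi\|\le U\Big(\max_{I^+}|f|+\max_{S\cap I^{++}}|\psi|\Big).\tag{3.1}$$
If $f=0$ on $I$, then $P_I\psi=0$, because $E$ is transcendental.

**Definition 3.1.** A vertex $x$ is *anchored* at scale $(\ell,\mu)$ if every function $\psi$ satisfies
$$|\psi(x)|\le e^{\ell}\max_{\Lambda_\ell(x)}|(H-E)\psi|+e^{-\mu\ell}\max_{\Lambda_{\ell+1}(x)}|\psi|.\tag{3.2}$$
Let $S$ be the set of anchored vertices. A vertex $x$ is

- *good* if it lies in $S$ or in an $S$-island of diameter at most $\rho$;
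- *safe* if all of $\Lambda_{2\ell}(x)$ is good;
- *stable* if it is safe and remains so after any change of the edges at any one vertex.

These properties depend only on the edges in $\Lambda_{4\ell}(x)$.

**Lemma 3.1.** *Let $x$ be safe and $f=(H-E)\psi$. Suppose that $x\in S$, or that $f=0$ on $\Lambda_\rho(x)$. Then, with $\ell'=\ell+2\rho+5$ and $\tau=Ue^{-\mu\ell}$,*
$$|\psi(x)|\le e^{2\ell}\max_{\Lambda_{\ell'}(x)}|f|+\tau\max_{S\cap\Lambda_{\ell'}(x)}|\psi|.$$

*Proof.* Let $x\in S$. Subtract from $\psi$ the functions $P_I\psi$, for all islands meeting $\Lambda_{\ell+1}(x)$. The values on $S$ are unchanged, the source grows by at most a factor $U$, and (3.1) bounds the new function on these islands. Now apply (3.2). Only points within distance $\ell+\rho+3$ of $x$ are used. If $x\notin S$, use (3.1) on its island, and then the first case at the points of $S\cap I^{++}$. ∎

Fix a center $c$. Let $a=10\ell$, $A_0=\emptyset$, $A_1=\Lambda_a(c)$ and $A_j=\Lambda_{ja}(c)\setminus\Lambda_{(j-1)a}(c)$. Write $\|\psi\|_j=\max_{A_j}|\psi|$, and say that $\psi$ *grows at $j$* if $\|\psi\|_{j-1}\le\|\psi\|_j$.

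Let $\mathrm{Sol}_j$ be the space of functions on $\Lambda_{ja+1}(c)$ that are solutions on $\Lambda_{ja}(c)$. We count resonances by
$$n_j(c)=\min\{\operatorname{codim}N:\ N\subset\mathrm{Sol}_j\text{ is a subspace whose elements all grow at }j\}.$$
Then $n_1=0$, and
$$n_{j+1}\le n_j+\#\{x\in A_j:x\text{ is not safe}\}.\tag{3.3}$$
Indeed, suppose $\psi\in\mathrm{Sol}_{j+1}$ vanishes at the unsafe points of $A_j$. By Lemma 3.1,
$$\|\psi\|_j\le\tau\max(\|\psi\|_{j-1},\|\psi\|_{j+1}),\tag{3.4}$$
so growth at $j$ implies growth at $j+1$.

A *stage* consists of the layers $A_j,\dots,A_{j'}$, where $j'=j+100\ell$. Let $\mathcal F_j$ be generated by the edges in $\Lambda_{(j+1)a}(c)$.

**Lemma 3.2.** *Let $ja\le2L$. Let $\mathcal A\in\mathcal F_{j'}$ be the event that all vertices of the stage are stable and $n_{j'}\ge n_j\ge1$. Then $\mathbb P(\mathcal A\mid\mathcal F_j)\le1-\ell^{-2d-1}$.*

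*Proof.* Put $\eta=\tau^\ell\le\exp(-\ell^{3/2}/2)$. Condition on $\mathcal F_j$, with $n_j\ge1$. Fix a subspace $N$ attaining $n_j$, and a subspace $N'\supset N$ with one more dimension.

**1.** Let $\omega\in\mathcal A$. Since $n_{j'}\ge n_j$, some $\psi_\omega\in\mathrm{Sol}_{j'}$ restricts to an element of $N'$ and does not grow at $j'$. By (3.4) and downward induction,
$$0<\|\psi_\omega\|_i\le\tau\|\psi_\omega\|_{i-1},\qquad j\le i<j'.\tag{3.5}$$
Its restriction is thus not in $N$. We normalize so that the difference of any two of the $\psi_\omega$ restricts to an element of $N$. Put $T_\omega=\|\psi_\omega\|_{j'-1}$, $z=j+50\ell$ and $Z=A_{z-1}\cup A_z\cup A_{z+1}$.

We shall use the following comparison. Suppose the stage is safe and $\chi$ restricts to an element of $N$. Suppose that, on $\Lambda_{j'a}(c)$, the function $(H-E)\chi$ is bounded by $s$ and supported within distance one of a set $X\subset Z$. Then
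$$|\chi(y)|\le\|\chi\|_{j'}+2e^{2\ell}s\tag{3.6}$$
at each $y$ in the stage that is anchored or farther than $\rho+1$ from $X$. To see this, take such a $y$ with $|\chi(y)|$ maximal. If $y\notin A_{j'}$, apply Lemma 3.1 at $y$ and use $\|\chi\|_{j-1}\le\|\chi\|_j$.

**2.** The *star* of $x$ is the set of open edges at $x$. A *move* for $\omega$ is a pair $\xi=(x,\sigma)$, with $x\in Z$ and $\sigma$ a nonempty star, subject to two conditions: the star of $x$ in $\omega$ is $\sigma$ or empty, and $x$ is anchored when its star is $\sigma$. The move exchanges these two stars.

Give $x$ the star $\sigma$. Iterating Lemma 3.1 shows that a solution on $\Lambda_{(\ell+1)a}(x)$ is bounded at $x$ by $\eta$ times its maximum on $\Lambda_{(\ell+1)a}(x)\setminus\Lambda_{\ell a}(x)$. By Hahn–Banach there is a functional $\Phi_\xi$, supported on this shell and of $\ell^1$ norm at most $\eta$, with $\Phi_\xi\psi=\psi(x)$ for all such solutions. We choose it as a function of the edges touching that box. Put
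$$h_\omega(\xi)=|\Phi_\xi\psi_\omega|,\qquad\Sigma_\omega=\sum_\xi h_\omega(\xi).$$
By Lemma 3.1, some anchored $x\in Z$ has $|\psi_\omega(x)|\ge\|\psi_\omega\|_z$, and isolating it is a move. With (3.5) this yields
$$T_\omega\le\eta\|\psi_\omega\|_{z+3}\le\eta\Sigma_\omega.\tag{3.7}$$
Call $\xi$ *heavy* if $h_\omega(\xi)\ge\sqrt\eta\,\Sigma_\omega$. There are at most $CL^d$ moves, so the heavy ones carry at least half of $\Sigma_\omega$.

**3.** We show that a heavy move leads out of $\mathcal A$. Suppose $\omega,\xi\omega\in\mathcal A$. Of the two associated functions, let $\psi_1$ belong to the configuration with star $\sigma$, whose Hamiltonian we call $H_1$. Let $\psi_2$ be the other. Put $\beta=|\psi_1(x)|$ and $T=T_\omega+T_{\xi\omega}$.

Since $E\ne0$, we have $\psi_2(x)=0$, and so $(H_1-E)\psi_2=s\delta_x$ for some $s$. Green's identity on $\Lambda_{(j'-1)a}(c)$ gives $|s|\beta\le CL^dT^2$. As $x$ is anchored, (3.6) gives $\beta\le T+2e^{2\ell}|s|$. Hence $\beta\le e^{2\ell}T$.

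Next apply (3.6) to $(\psi_1-\psi_2)1_{\{x\}^c}$, with $x$ isolated. Its source is at most $\beta$, so $|\psi_1-\psi_2|\le3e^{4\ell}T$ beyond distance $\rho+1$ from $x$. By (3.7), $T\le\eta(2\Sigma_\omega+3e^{4\ell}T)$, whence $T\le4\eta\Sigma_\omega$. Finally,
$$h_\omega(\xi)\le\beta+3\eta e^{4\ell}T<\sqrt\eta\,\Sigma_\omega.$$

**4.** We bound the weight arriving at a fixed configuration $\omega'$. Divide all pairs $(x,\sigma)$ into $C\ell^{2d}$ classes, such that the vertices in one class are more than $3\ell a$ apart. Within one class, consider the moves $\xi$ that are heavy for some $\omega_\xi\in\mathcal A$ and take it to $\omega'$. Put $b_\xi=h_{\omega_\xi}(\xi)$.

Let $\xi,\zeta$ be two such moves and $X$ the set of their two vertices. Apply (3.6) to $\chi=(\psi_{\omega_\xi}-\psi_{\omega_\zeta})1_{X^c}$, with both vertices isolated. The stage is still safe, since no box of radius $4\ell$ sees both changes.

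Let $M$ be the maximum of $|\chi|$ on the two shells. At the vertex of $\xi$, one of the two functions vanishes and the other equals its image under $\Phi_\xi$. That value is at most $b_\xi+\eta M$, and similarly for $\zeta$. Also $T_{\omega_\xi}\le b_\xi$ by (3.7). Thus (3.6) gives $M\le Ce^{2\ell}(b_\xi+b_\zeta)$.

Now $\zeta$ is also a move for $\omega_\xi$, with the same functional, so $h_{\omega_\xi}(\zeta)\ge b_\zeta-\eta M$. Summing over the class gives $\Sigma_{\omega_\xi}\ge\frac12\sum_\zeta b_\zeta$. Therefore $\sum_\xi b_\xi/\Sigma_{\omega_\xi}\le2$.

**5.** Send the mass $\mathbb P(\omega\mid\mathcal F_j)\,h_\omega(\xi)/\Sigma_\omega$ along every heavy move. A move changes probabilities by a bounded factor. Steps 2–4 then give $\frac12\mathbb P(\mathcal A\mid\mathcal F_j)\le C\ell^{2d}\,\mathbb P(\mathcal A^c\mid\mathcal F_j)$. ∎

**Theorem 3.1.** *Suppose $\mathbb P(0\text{ is not good})\le L^{-2d}$. Then, with probability at least $1-e^{-\ell/2}$:*

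*(a) The unstable vertices of $\Lambda_{10L}$ are covered by $\ell$ boxes of radius $10\ell$.*

*(b) For all $c\in\Lambda_{5L}$ and $r\le L$, there is $j$ with $r\le(j-1)a\le r+\ell^{3d+7}$, such that $n_j(c)=0$ and the stage beginning at $j$ is safe.*

*Proof.* A vertex is unstable with probability at most $C\ell^{2d}L^{-2d}$. If (a) fails, there are $\ell$ unstable vertices at mutual distances above $10\ell$. By independence, this has probability at most $e^{-\ell}$.

For fixed $c$ and $r$, take $\ell^{3d+4}$ consecutive stages beyond radius $r$. By Lemma 3.2, except with probability $e^{-\ell}$, the event $\mathcal A$ fails in at least $2\ell^{d+2}$ of them. Given (a), at most $2\ell$ stages contain an unstable vertex. By (3.3), the increases of $n_j$ total at most $\ell^{d+2}$, so at most that many stages decrease it. Some stable stage therefore begins with $n_j=0$. A union bound over $c$ and $r$ finishes the proof. ∎

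## 4. Percolation Theory and Decay Estimates

In this section we verify the hypothesis of Theorem 3.1 at $p=p_c$. Auxiliary symbols are local to each proof.

### 4.1 The Critical One-Arm Probability

Let $C_r(x)$ be the cluster of $x$ inside $\Lambda_r(x)$. We first show that a long cluster rarely keeps much of its mass near one point.

**Lemma 4.1.** *For $1\le b\le R/3$ and $B\ge1$,*
$$\mathbb P\big(0\leftrightarrow\partial\Lambda_R,\ |C_{4R}(0)|\le B\,|C_{2R}(0)\cap\Lambda_b|\big)\le C(\log R)\sqrt{Bb/R}.$$

*Proof.* For dyadic $\lambda$, let $q$ be the probability that this event occurs with $\lambda\le|C_{2R}(0)\cap\Lambda_b|<2\lambda$. Work in $\Lambda_{3R}$, and join each vertex to an extra vertex $X$ with probability $1-e^{-h}$, where $h=1/(2B\lambda)$.

For $1\le l\le R/(3b)$, let $F_l$ indicate that a set has at least $\lambda$ points within distance $b$ of $\partial\Lambda_{3lb}$. The origin reaches this surface and avoids $X$ with probability at least $q/e$. The cluster of any point of the surface satisfies $F_l=1$ and avoids $X$ with probability at least $q/e$. By Lemma A.1, the cluster $\mathcal C$ of the origin satisfies $\mathbb E[F_l(\mathcal C);0\nleftrightarrow X]\ge(q/e)^2$.

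On the other hand, $\sum_lF_l(\mathcal C)\le|\mathcal C|/\lambda$ and $\mathbb E[|\mathcal C|;0\nleftrightarrow X]\le1/h$. Hence $q^2\le CBb/R$. Now sum over $\lambda$. ∎

A *sector* is an image of $\{n\}\times[0,n]^{d-1}$ under a symmetry of $\Lambda_n$. There are $G=d2^d$ sectors. The next lemma says that slow decay of $\theta$ would let us steer any cluster.

**Lemma 4.2.** *Suppose $\theta_{8^J}\ge\exp(-J^{1/4})$ for infinitely many $J$. Then for each $\varepsilon>0$ there are arbitrarily large $n$ with the following properties, where $w=\lfloor n/(6d)\rfloor$.*

*(a) $\mathbb P(\Lambda_n\leftrightarrow\partial\Lambda_{\lceil n/\varepsilon\rceil})\ge1/2$.*

*(b) For every sector $\mathcal S$, every set $o$ outside $\Lambda_{2w}$, and any prescribed states of the edges outside $\Lambda_{2n}$,*
$$\mathbb P(o\leftrightarrow\Lambda_w,\ o\nleftrightarrow\mathcal S+\Lambda_{2w})\le\varepsilon.$$

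*Proof.* Limits are taken as $J\to\infty$ along the given sequence.

**1.** We choose the scales. Put $\delta=J^{-3/4}$, $k=\lceil J^{1/3}\rceil$ and
$$u_l(x)=|C_{8^l}(x)|^{-\delta}\,1\{x\leftrightarrow\partial\Lambda_{8^l}(x)\},\qquad\Theta_l=\mathbb E\,u_l(0).$$
The $u_l$ decrease with $l$, and $\Theta_J\ge\exp(-CJ^{1/4})$. By pigeonholing, there are $j\in[J/2,J-4k]$ and $i\in[j+k,j+2k)$ with
$$\Theta_{j+4k}\ge(1-\epsilon)\Theta_j,\qquad\Theta_i-\Theta_{i+1}\le C\delta\,\Theta_j,\qquad\epsilon=C\delta k\to0.\tag{4.1}$$
Set $m=8^j$, $R=8^i$ and $n=8^{j+3k}$. Let $\mathbb Q$ be the measure with density $u_j(0)/\Theta_j$. This density depends only on $\Lambda_m$, and $\mathbb Q(0\leftrightarrow\partial\Lambda_{8^kn})\ge1-\epsilon$. This proves (a).

Call $x$ *regular* if $u_{j+4k}(x)\ge u_j(x)/2>0$ and $|C_{8R}(x)|\le K|C_R(x)|$. If only the second condition fails, then $u_i-u_{i+1}\ge\frac12(1-K^{-\delta})u_j$. So (4.1) gives $\mathbb Q(0\text{ is regular})\ge3/4$ for a large constant $K$.

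Let each regular $x$ distribute the mass $u_j(x)$ evenly over $C_R(x)$. If $z$ receives mass from $x$, then $u_j(z)\ge u_j(x)/2$ and $x\in C_{2R}(z)\subset C_{8R}(x)$. Hence $z$ receives at most $2Ku_j(z)$ in all. By translation invariance, every covariant property $\mathcal P$ of vertices satisfies
$$\mathbb E_{\mathbb Q}\big[\text{fraction of }C_R(0)\text{ having }\mathcal P;\ 0\text{ regular}\big]\le2K\,\mathbb Q(0\text{ has }\mathcal P).\tag{4.2}$$

**2.** Tile $\mathbb Z^d$ by *blocks* of side $b=Jm$, with an independent uniform shift. Put $\eta=\epsilon^{1/(2G)}$. Call $z$ an *$\mathcal S$-seed* if, given the edges in its block, it is joined to $z+\mathcal S$ inside $\Lambda_n(z)$ with probability at least $1-\eta$.

With $\mathbb Q$-probability $1-o(1)$, the block of $0$ contains $\Lambda_m$, and the conditional probability of missing $\partial\Lambda_n$ is at most $\sqrt\epsilon$. Harris' inequality then makes $0$ a seed for some sector.

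Suppose next that $0$ is regular and that the block of $z\in C_R(0)$ contains a fraction at least $2^{-k}$ of $C_R(0)$. Then the event of Lemma 4.1 occurs at $z$, with $B=K2^k$. Its $\mathbb Q$-probability at the origin is at most $CJ^{3/2}2^{-k}/\Theta_j=o(1)$.

Apply (4.2) to these two properties. With $\mathbb Q$-probability at least $1/2$, there is a sector whose seeds in $C_R(0)$ occupy at least $2^k/(2G)$ blocks. By symmetry, this holds for the given sector with probability at least $1/(2G)$. From now on "seed" refers to this sector.

Let $W$ contain each block independently with probability $2^{-k/2}$. Since $u_j\le1$, we obtain
$$\pi:=\mathbb P\big(C_R(0)\text{ contains a seed in a block of }W\big)\ge\Theta_j/(4G).\tag{4.3}$$

**3.** Place $c8^k$ disjoint concentric shells of thickness $4R$ in $\Lambda_{2w}\setminus\Lambda_w$, each with its own independent tiling. Reveal them from the outside inward. At each shell use only its edges and those outside it. Call the shell a *success* if $o$ is joined to a seed whose block lies in the shell, or if $o$ is not joined to the middle surface $A$.

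We claim that, given the past, success has probability at least $\pi^2/10$. We may assume $\mathbb P(o\leftrightarrow A)\ge1/2$. Condition on the tiling, on $W$, and on the edges in $W$. The seeds in $W$ now form a fixed set. Let $A'$ consist of those $y\in A$ for which $C_R(y)$ meets this set with conditional probability at least $\pi/2$. By (4.3), each fixed $y\in A$ lies in $A'$ with probability at least $\pi/2$.

Apply Lemma A.2 to the first point of $A$, in a fixed order, that is joined to $o$. This gives
$$\mathbb P(o\leftrightarrow A')\ge\pi/4-C\sqrt{2^{-k/2}J}\ge\pi/5.$$
Lemma A.1, applied conditionally with the relay set $A'$, proves the claim.

Since $8^k\pi^2/J^4\to\infty$, the following holds outside an event of probability $o(1)$. If $o\leftrightarrow\Lambda_w$, then $o$ is joined to seeds $z_1,\dots,z_{J^4}$ in different shells.

**4.** Fix the tilings. Let $W'$ contain each block lying inside its shell independently with probability $J^{-2}$. Let $A''$ be the set of vertices joined to $\mathcal S+\Lambda_{2w}$ with probability at least $1-\sqrt\eta$, given $W'$ and its edges.

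A fixed seed whose block is in $W'$ lies outside $A''$ with probability at most $\sqrt\eta$, given its own block. By Lemma A.2, the same bound holds for each $z_l$, up to an error $C\sqrt{J^{-2}J}$. So the expected number of $z_l$ lying in $W'$ but not in $A''$ is $o(J^2)$. When the $z_l$ exist, at least $J^2/2$ of them lie in $W'$ with probability $1-o(1)$.

Hence $\mathbb P(o\leftrightarrow\Lambda_w,\ o\nleftrightarrow A'')=o(1)$. Finally, Lemma A.1 gives $\mathbb P(o\leftrightarrow A'',\ o\nleftrightarrow\mathcal S+\Lambda_{2w})\le\sqrt\eta$. ∎

*Proof of Proposition 2.1.* By monotonicity of $\theta$, it suffices to refute the hypothesis of Lemma 4.2. Tile $\mathbb Z^d$ by cubes of side $r$. Let $\mathcal T(r,\varepsilon)$ be the statement that
$$\mathbb P(o\leftrightarrow Q,\ o\nleftrightarrow Q')\le\varepsilon$$
for all cubes $Q,Q'$ sharing a face, all sets $o$ farther than $10dr$ from $Q$, and any prescribed states of the edges farther than $10dr$ from $Q$.

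Lemma 4.2(b) implies $\mathcal T(10n,C\varepsilon)$, by steering as in [GM]. Take coordinates centered in $Q'$, and put $\phi(x)=\sum_l\max(|x_l|,n)$. Consider the boundedly many boxes $\Lambda_w(x)$ with $x\in w\mathbb Z^d$ and $\phi(x)\le16dn$. Exclude the failure event in (b) for all these boxes and all sectors. If $o$ reaches such a box and some $|x_l|\ge2n$, use the sector perpendicular to the $l$-th axis with all signs pointing toward the origin. Then $o$ reaches a box with smaller $\phi$. So $o\leftrightarrow Q$ implies $o\leftrightarrow Q'$.

Next, $\mathcal T(r,\varepsilon)$ implies $\mathcal T(200dr,(C\varepsilon)^2)$. Surround the large cube $Q$ by two shells of $r$-cubes, at distances $90dr$ and $30dr$. Each shell is connected through faces and contains a cube of $Q'$. Using only the edges at distance at least $60dr$ from $Q$, the set $o$ reaches the outer shell but not $Q'$ with probability at most $C\varepsilon$. Given those edges, the same bound holds for the inner shell. If $o\leftrightarrow Q$ and $o\nleftrightarrow Q'$, both events occur.

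For small $\varepsilon$ we thus have $\mathcal T(r_l,\varepsilon_l)$ with $r_l=10n(200d)^l$ and $\sum\varepsilon_l\le C\varepsilon$. Take $o=\Lambda_n$. Let $\mathcal D_l$ consist of the $r_l$-cubes at distances between $20dr_l$ and $30dr_{l+1}$ from the origin. Outside an event of probability $C\varepsilon$, reaching one cube of $\mathcal D_l$ implies reaching all of them, and hence one of $\mathcal D_{l+1}$, for every $l$. By Lemma 4.2(a), there is an infinite cluster with positive probability.

Both inputs to this argument involve finitely many random edges. They persist, with slightly worse constants, for some $p<p_c$. This is a contradiction. ∎

### 4.2 Percolation Estimates

We first construct the scatterers. As in [BO], they come from the presence or absence of a leaf. Along a path $x_0,x_1,\dots$, define the *state* at the edge $x_{k-1}x_k$ to be $(\psi(x_k),\psi(x_{k-1})/E)$. Passing two vertices multiplies the state of a solution by
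$$M_0=\begin{pmatrix}E^2-1&-E^2\\1&-1\end{pmatrix}\qquad\text{or}\qquad M_1=\begin{pmatrix}1&-1\\0&1\end{pmatrix}M_0.$$
The first matrix applies when neither vertex has another neighbor. The second applies when the second vertex carries a leaf. Both extend to $E=0$. Put $N=2\cdot10^8$.

**Lemma 4.3.** *Each $E_0\in\mathcal I$ has a neighborhood on which the following holds for some $\kappa\in(0,1)$. There are $N^2$ distinct words in $M_0,M_1$, all rearrangements of one word, with products $A_i\Delta B_j$ for $1\le i,j\le N$. Here $A_i,B_j\in SL_2(\mathbb R)$ and $\Delta=\operatorname{diag}(\lambda,\lambda^{-1})$, with $\lambda\ge100\kappa^{-2}$. For every matrix $P\ne0$:*

1. *$|e_1^TB_jP|\ge\kappa\|B_jP\|$ for all but at most one $j$;*
2. *$|e_2^TA_i^{-1}P|\ge\kappa\|A_i^{-1}P\|$ for all but at most one $i$;*
3. *$|(B_jPA_i)_{11}|\ge\kappa\|B_jPA_i\|$ for all but at most $2N$ pairs.*

*Proof.* Let $\Gamma$ be the semigroup generated at $E_0$. A nonempty finite invariant set of lines would be invariant under the unipotent matrix $M_1M_0^{-1}$. It would then be $\{\mathbb Re_1\}$, which $M_0$ moves. So all orbits of lines under $\Gamma$ or $\Gamma^{-1}$ are infinite. Also $\Gamma$ is unbounded, since otherwise its closure would be a compact group containing that unipotent matrix.

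Take $g_n\in\Gamma$ with $\|g_n\|\to\infty$ and $g_n/\|g_n\|\to uv^T$. If $g\in\Gamma$ satisfies $v^Tgu\ne0$, then $|\operatorname{tr}gg_n|\to\infty$. Thus $\Gamma$ contains an element $h=V\operatorname{diag}(\lambda_0,\lambda_0^{-1})V^{-1}$ with $\lambda_0>1$ and $\det V=1$.

Choose $g,g'\in\Gamma$ so that neither $gVe_1$ nor $g'^{-1}Ve_2$ is an eigenvector of $h$. Set
$$A_i=h^igh^{N-i}V,\qquad B_j=V^{-1}h^{N-j}g'h^j,\qquad\Delta=V^{-1}h^kV.$$
The lines $\mathbb RA_ie_1$ are distinct, and so are the lines $\mathbb RB_j^{-1}e_2$. Near $E_0$, any line is therefore close to at most one member of each family. Applying this to the singular vectors of $P$, and then to $PA_ie_1$, gives (1)–(3) with $\kappa$ independent of $k$. Now take $k$ large. ∎

Realize each word by a *comb*. This is a straight *spine* $x_0,\dots,x_R$ with leaves, in which $x_1,\dots,x_{R-3}$ spell the word and $x_{R-2},x_{R-1}$ both carry leaves. Tile $\mathbb Z^d$ by translates of $\{0,\dots,R\}^d$. Place the spine in a fixed position across each tile, with the whole comb in the interior except for $x_0$ and $x_R$.

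A tile is a *slot* if the open edges touching its interior form one of these combs. The pair $(i,j)$ is its *label*. The *skeleton* consists of the set of slots and the open graph with their leaves removed. All combs have the same number of edges. Hence, given the skeleton, the labels are independent and uniform.

**Definition 4.1.** An *$(m,D)$-wire* is a connected set of skeleton vertices, of diameter at most $D$, joined to the rest of the skeleton by exactly two edges. It must contain $m$ spines that every self-avoiding path through it traverses, all with the same orientation. An edge is *wired* if it has an endpoint in a wire.

**Proposition 4.1.** *Let $n$ be large and $m=8\lceil(\log n)^2\rceil$. There is $D\le\sqrt n$ such that, for every $x$, an open path of unwired edges joins $x$ to $\partial\Lambda_n(x)$ with probability at most $\exp(-(\log n)^2)$.*

*Proof.* Let $M=C_1m$ with $C_1$ a large integer, and put
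$$r=\lceil e^{(\log\log n)^5}\rceil,\qquad D=4Mr,\qquad t=D^{-d-2}.$$
By Proposition 2.1, $M\theta_r\to0$. The event is local, so we may work on a tiled torus of side at least $10n$. Fix $y\in\partial\Lambda_n(x)$.

Independently give each edge the mark A with probability $a$, or the mark B with probability $b$, where $a+b\le t$. Let $G^*$ be the open graph without the A-edges and without the wired B-edges. Let $F(a,b)$ be the probability that $x\leftrightarrow y$ in $G^*$. On this event, let $\Pi$ be the set of edges lying on every connection, and let $\Pi_0$ be its unmarked part. Russo's formula gives
$$-(1-a-b)\,\partial_aF=\mathbb E|\Pi_0|,\qquad-(1-a-b)\,\partial_bF=\mathbb E\,\#\{e\in\Pi_0\text{ wired}\}.$$
We shall prove, for some $c_0\in(0,1)$, that
$$\mathbb E\,\#\{e\in\Pi_0\text{ wired}\}\ge c_0\,\mathbb E|\Pi|-CMF.\tag{4.4}$$

**1.** Call $e$ *clean* if no edge within distance $10D$ is marked. If $e\in\Pi$ is not clean, take the set of marked edges linked to it by steps of length at most $10D$. Erase these marks, and declare each of these edges open exactly when it belonged to $G^*$. Being wired is decided within distance $2D$, so $G^*$ is unchanged.

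There are at most $(CD^d)^k$ such sets with $k$ edges. For each one, the preimages of a configuration weigh at most $(Ct)^k$ times as much as it does. So the expected number of edges of $\Pi$ that are not clean is at most $CtD^d\,\mathbb E|\Pi|$.

**2.** Orient $e=uv\in\Pi$ from $x$ to $y$. Its *sausage* is the component of $v$ in $G^*\setminus\Pi$. Call the sausage *big* if it reaches distance $r$ from $v$. In that case Menger's theorem gives edge-disjoint paths from $v$ to $y$ and from $v$ to $\partial\Lambda_r(v)$.

Condition on the marks, with $e$ clean, and on the edges farther than $2D$ from $e$. Then $G^*$ is an independent percolation. Condition also on the cluster of $x$ in $G^*\setminus e$, and apply the van den Berg–Kesten inequality outside it. The expected number of clean edges of $\Pi$ with a big sausage is thus at most $\theta_r\,\mathbb E|\Pi|$.

**3.** Call a slot *pivotal* if its spine lies in $\Pi$. Let $e\in\Pi$ be clean and farther than $10R$ from $x$ and $y$. Let $T$ be a tile meeting $e$, and let $Q$ be the cube of $3^d$ tiles centered at $T$.

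Take a self-avoiding connection from $x$ to $y$. Its first and last vertices in $Q$ are distinct. Close all edges touching $Q$, except those by which the path first enters and last leaves. The graph $Q\setminus\operatorname{int}T$ is 2-connected, so two disjoint paths in it join these vertices to the ends of the spine of $T$. Open these paths and a comb.

Now $T$ is a pivotal slot. The modification is bounded, and it does not affect the status of any marked edge. With step 1, the expected number of pivotal slots is at least $c_1\mathbb E|\Pi|-CF$, where $c_1>0$ depends only on the combs and on $d$.

**4.** List $\Pi$ in order and cut it into groups of $M$ edges. Call a complete group *fine* if its edges are clean and their sausages are not big. The sausages between its first and last edges form a set of diameter at most $D$, with exactly two boundary edges in the open graph.

Assign each pivotal slot to the group containing its first edge. A fine group with more than $2m+2$ assigned slots contains $m$ full spines of the same orientation. It gives a wire, so all its edges are unmarked and wired. Consequently,
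$$c_1\mathbb E|\Pi|-CF\le\mathbb E\,\#\{e\in\Pi_0\text{ wired}\}+\Big(\frac{2m+2}{M}+CMtD^d+M\theta_r\Big)\mathbb E|\Pi|+MF.$$
This proves (4.4) when $C_1$ is large.

**5.** On the line $(a,b)=(c_0(t/2-s),s)$, inequality (4.4) gives $dF/ds\le CMF$. Hence $F(0,t/2)\le2F(c_0t/2,0)$. The left side bounds the probability of an unwired connection. The right side refers to Bernoulli percolation with parameter $p'=p_c(1-c_0t/2)$.

Let $g_p(k)$ be the probability of a connection to $\ell^1$-distance $k$. Menshikov's inequality [Gr, §5.2] states that
$$g_{p'}(n)\le g_{p_c}(n)\exp\Big\{-(p_c-p')\Big(\frac{n}{\sum_{k=0}^ng_{p_c}(k)}-1\Big)\Big\}.$$
By Proposition 2.1, the exponent is at most $-ct\exp(c(\log n)^{1/4})\le-(\log n)^3$. Now sum over $y$. ∎

### 4.3 Decay Estimates

**Theorem 4.1.** *Fix $b>0$. For all large $\ell$ and all transcendental $E\in\mathcal I$,*
$$\mathbb P_{p_c}\big(0\text{ is not good at scale }(\ell,\ell^{-1/2})\big)\le\ell^{-b}.$$

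*Proof.* By compactness, we may restrict $E$ to one neighborhood from Lemma 4.3. Let $\rho$ and $U$ be as in section 3. Apply Proposition 4.1 with $n=\lfloor\rho/8\rfloor$ at every point of $\Lambda_{3\ell}$, and condition on a skeleton containing none of the unwired paths in question.

**1.** We construct the barrier. Among the wires that meet $\Lambda_{3\ell}$ and are maximal under inclusion, select a maximal disjoint family. Cut each selected wire at one edge of its $m$ spines. Call this edge its *port*, and call the resulting components *cells*.

Whatever ports are chosen, each cell meeting $\Lambda_{2\ell}$ has diameter at most $\rho$. Otherwise a self-avoiding path in the cell would contain a wired edge at distance at least $n$ from both ends. The path then passes through a maximal wire $X$ and uses both its boundary edges. If $X$ is not selected, it meets a selected wire not contained in $X$. That wire contains a boundary edge of $X$. In either case the path passes through a selected wire, and so through its port.

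Let $S$ now denote the set of endpoints of ports. Each $S$-island lies in a cell. It suffices to show that every $x\in S\cap\Lambda_{2\rho}$ is anchored.

Given $\psi$, put $F=\max_{\Lambda_\ell(x)}|(H-E)\psi|$. Use Lemma 2.1(3) to remove the source from each island contained in $\Lambda_{\ell-2}(x)$. This produces a function $\tilde\psi$ that is a solution on these islands. It has source at most $UF$, and it differs from $\psi$ on $S$ by at most $UF$.

We shall attach to each port $e$ a size $s_e$, comparable within a factor $U$ to the maximum of $|\tilde\psi|$ at its endpoints, such that
$$s_e\le UF+\tfrac12\max\{s_{e'}:\operatorname{dist}(e,e')\le2\rho\}\tag{4.5}$$
for ports in $\Lambda_{\ell-5\rho}(x)$. Iterating (4.5) $\lfloor\ell/(3\rho)\rfloor$ times gives (3.2), since $\ell/\rho\ge\ell^{9/10}$.

**2.** Suppose $|E|\le1/(2U)$, with the $U$ of (3.1). Take as port the edge $x_{R-2}x_{R-1}$ of the first slot. Each endpoint $y$ has a leaf $y'$, and $\tilde\psi(y)=E\tilde\psi(y')$. So (4.5) follows from (3.1). From now on $|E|>1/(2U)$.

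**3.** We choose the ports. Condition on all labels except those of the $m$ slots in each selected wire. Consider one wire, with labels $(i_q,j_q)$ for $1\le q\le m$.

The piece between two consecutive words is a finite connected graph attached by two edges. Its Green's function between the attachment points is a nonzero rational function over $\mathbb Q$, as the expansion at infinity shows. Since $E$ is transcendental, the piece has a transfer matrix in $SL_2(\mathbb R)$. We use no bound on this matrix.

*Position $q$* is the spine edge in slot $q$ between the factors $B_{j_q}$ and $\Delta$. States there are expressed in the basis $V$. For $q<q'$, write the transfer matrix between the two positions as $M_{qq'}\Delta$. Then $M_{qq'}=B_{j_{q'}}PA_{i_q}$, where $P$ involves only the slots strictly between. Call the pair *aligned* if $|(M_{qq'})_{11}|\ge\kappa\|M_{qq'}\|$.

The following rule is a simple form of the pivoting technique for random products [Go]. Start with the list $1,\dots,m$. As long as two consecutive entries are not aligned, delete the leftmost such pair.

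The deleted pairs form a non-crossing matching, and there are at most $3^m$ of these. For a given matching, examine its pairs in order of length. Each pair brings in two fresh variables $i_q,j_{q'}$. By Lemma 4.3(3), at least $3m/4$ entries survive, except with probability $3^m(2/N)^{m/8}$. We take as port the position of survivor number $3m/8$, or position $1$ in the exceptional case. This choice depends only on the labels of the wire itself.

**4.** We control the rest of the cell. Fix $k$. Cut the other selected wires at their ports. Cut the present wire at position $k$ and at its *entrance*, the edge $x_0x_1$ of its first slot. Let $\mathcal C$ be the piece containing $x_0$. It does not depend on the labels between the entrance and position $k$.

Consider solutions on $\mathcal C$ with one free value beyond each cut end. Each end carries a state $\Psi$. For two such solutions, Green's identity reads $\sum\pm\Psi\wedge\Psi'=0$.

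Let $\mathcal K$ be the set of entrance states of solutions whose other states satisfy $\sum|\Psi|^2\le1$. Then $|v\wedge v'|\le1$ on $\mathcal K$. If $\mathcal K$ spans $\mathbb R^2$, it is bounded. Two vectors in its closure with maximal wedge product then give $P_0\in SL_2(\mathbb R)$ with $\mathcal K\subset P_0\{|v|\le\sqrt2\}$. Otherwise, let $P_0$ have rank one and range containing $\mathcal K$.

Let $P_q$ be the transfer matrix from the entrance to position $q$, multiplied on the right by $P_0$. Say that $q<k$ *fails* if $|e_1^TP_q|<\kappa\|P_q\|$. Given the preceding labels, this has probability at most $1/N$. So fewer than $m/8$ indices fail, except with probability $2^mN^{-m/8}$.

The same holds from the other end of the wire, by Lemma 4.3(2). Summing over $k$ and including step 3, the exceptional probability for one wire is at most $2^{-m}$. We exclude these events for all selected wires meeting $\Lambda_{2\ell}$. The total probability excluded in this proof is at most $\ell^{-b}$.

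**5.** Consider the cone $|Y_1|\ge\kappa|Y|/4$. If $Y$ lies in it, then $|(\Delta Y)_2|\le\kappa|(\Delta Y)_1|/10$. For an aligned pair, it follows that $M_{qq'}\Delta$ preserves the cone and at least doubles lengths in it.

One of the first $m/8$ survivors does not fail. Choose a unit vector $v$ maximizing the first component of $P_qv$ there, and propagate to the port. We obtain a nonzero vector $Y=P_kv$ in the cone. If $\det P_0=1$, then $|Y|\ge\kappa2^{m/4}$. By the choice of $P_0$ and conservation of area, the port state $\Psi$ of any solution on the left cell satisfies
$$\frac{|\Psi\wedge Y|}{|Y|}\le C2^{-m/4}\Big(\sum_{\text{other ends}}|\Psi'|^2\Big)^{1/2}.\tag{4.6}$$
If $P_0$ has rank one, the left side is zero.

Since $(M^{-1})_{22}=M_{11}$ and $\|M^{-1}\|=\|M\|$ in $SL_2(\mathbb R)$, the same argument applies from the right, with the coordinates exchanged. It ends with the factor $\Delta^{-1}$ of slot $k$. Thus (4.6) holds for the right cell with a vector $Y'$ satisfying $|Y'_1|\le\kappa|Y'_2|/10$. In particular, $|Y\wedge Y'|\ge\kappa|Y||Y'|/8$.

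Let $s_e$ be the length of the state of $\tilde\psi$ at $e$. A source at a port endpoint can be absorbed in the free value beyond the cut, which changes the state by at most $UF$. A cell has at most $C\rho^d$ ends, and $2^{-m/4}\rho^d\to0$. The two inequalities (4.6) therefore give (4.5). ∎

## 5. Proof of the Main Theorem

We first carry out the inductive step of the multi-scale analysis, in the general scheme of Fröhlich and Spencer [FS].

**Proposition 5.1.** *On the event of Theorem 3.1, the origin is good at scale $(L,\mu')$, where $\mu'=\mu(1-C\ell^{-1/10})$.*

*Proof.* **1.** For $c$ and $j$ as in Theorem 3.1(b), call $\Lambda_{(j+1)a}(c)$ a *screened box*. Its *core* is $\Lambda_{(j-1)a}(c)$ and its *hull* is $\Lambda_{(j+10)a}(c)$.

Enclose in a core each box from (a) that meets $\Lambda_{3L}$. Whenever two hulls meet, replace them by a screened box whose core contains the smallest box around both. There are at most $2\ell$ operations, and each adds at most $3\ell^{3d+7}$ to the sum of the radii. We obtain screened boxes $D_i$ whose hulls are disjoint and have total diameter at most $R=\ell^{3d+9}$. All vertices of $\Lambda_{3L}$ outside the cores are safe.

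**2.** Let $S$ be the anchored set at scale $\ell$, and let $x\in S\cap\Lambda_L$ lie outside the $D_i$. Given $\psi$, put $F=\exp(L^{2/5})\max_{\Lambda_L(x)}|(H-E)\psi|$. Apply Lemma 2.1(3) to each $D_i$ whose hull lies in $\Lambda_L(x)$. We obtain a function $\tilde\psi$ that is a solution on these boxes. It has source at most $F$, and it differs from $\psi$ by at most $F$ outside them.

Around one such box, let $s_k=\max_{S\cap A_k}|\tilde\psi|$. Since $n_j=0$, the function $\tilde\psi$ grows at $j$. Lemma 3.1 gives first $\|\tilde\psi\|_j\le\tau s_{j+1}$, and then $s_{j+1}\le2e^{2\ell}F+s_{j+2}$.

Hence, for $y\in S\cap\Lambda_{L-2R}(x)$ outside the $D_i$,
$$|\tilde\psi(y)|\le3e^{2\ell}F+\tau|\tilde\psi(y')|.$$
Here $y'\in S$ lies outside the $D_i$. It is either within distance $\ell'$ of $y$, or in a hull within distance $\ell'$ of $y$. We may iterate $\lfloor(L-3R)/\ell'\rfloor$ times, and the resulting power of $\tau$ is at most $e^{-\mu'L}$. So $x$ is anchored at scale $(L,\mu')$.

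**3.** In $\Lambda_L$, the islands at scale $L$ are therefore contained in the union of the old islands and the $D_i$. No old island crosses the safe layers between $D_i$ and the boundary of its hull. Thus the new island of the origin, if there is one, has diameter at most $R\le L^{1/(5d)}$. ∎

*Proof of Theorem 2.1.* For $p<p_c$ all clusters are finite, and there is nothing to prove.

**1.** Take $\ell_0$ large and $\mu_0=\ell_0^{-1/2}$. Goodness depends on a finite set of edges that is independent of $E$. By Theorem 4.1, there is $p_1>p_c$ such that the hypothesis of Theorem 3.1 holds at scale $\ell_0$ for all $p\in[p_c,p_1)$ and all transcendental $E\in\mathcal I$. Fix such a $p$.

Put $\ell_{k+1}=\ell_k^\alpha$. By induction, the origin is good at scale $(\ell_k,\mu_k)$, with $\mu_k\ge\mu_0/2$, except with probability $e^{-\ell_{k-1}/2}$.

**2.** For any $E\in\mathcal I$, consider the functions on $\Lambda_{r+1}(x)$ that are solutions on $B=\Lambda_r(x)$ and are orthogonal to $\mathcal H(B)$. Let $t_r(x,E)$ be the largest value of $|\psi(x)|$ among those of norm one.

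For large $r$, choose $k$ with $\ell_k^2\le r<\ell_{k+1}^2$, and iterate Lemma 3.1 at scale $\ell_k$. This gives $\gamma,\zeta>0$ such that, for transcendental $E$,
$$\mathbb P\big(t_r(x,E)>e^{-\gamma r}\big)\le\exp(-r^\zeta).\tag{5.1}$$

By Lemma 2.1(2), the space just considered is the kernel of a surjective matrix that is affine in $E$. Now $t_r^2$ is a diagonal entry of the projection onto this kernel, so it is a rational function of degree at most $Cr^d$. The same lemma corrects a solution at $E'$ to one at $E$, and gives
$$|t_r(x,E)-t_r(x,E')|\le\exp(Cr^{2d})\,|E-E'|.\tag{5.2}$$

**3.** The set $\mathcal B_r(x)=\{E\in\mathcal I:t_r(x,E)>e^{-\gamma r}\}$ consists of at most $Cr^d$ intervals. By (5.1) and Fubini's theorem, their total length is at most $\exp(-r^\zeta/2)$, except with probability $C\exp(-r^\zeta/2)$. Choose a transcendental point in each interval.

Let $r'=\lfloor r^{\zeta/(5d)}\rfloor$. For $2r\le|y-x|\le8r$, the function $t_{r'}(y,\cdot)$ is independent of $\mathcal B_r(x)$. Apply (5.1) at the chosen points, and then (5.2), both at scale $r'$. By the Borel–Cantelli lemma, almost surely, for every $x$ and all large $r$,
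$$t_{r'}(y,E)\le2e^{-\gamma r'}\qquad\text{for all }E\in\mathcal B_r(x)\text{ and }2r\le|y-x|\le8r.\tag{5.3}$$

**4.** Let $\psi$ be a polynomially bounded solution on $\mathbb Z^d$, orthogonal to all finitely supported eigenfunctions, with $\psi(x)\ne0$. Its energy lies in $\mathcal B_r(x)$ for all large $r$. By (5.3),
$$|\psi(y)|\le e^{-\gamma r'/2}\max_{\Lambda_{r'+1}(y)}|\psi|$$
throughout that annulus. Iterating $\lfloor r/r'\rfloor$ times from a point with $4r\le|y-x|<4r+4$ shows that $\psi$ decays exponentially.

The spectral measure of $H$ is carried by the energies admitting a nonzero polynomially bounded solution [Ki, §7]. At a transcendental energy the orthogonality condition is automatic, so such an energy is an eigenvalue. The spectral measure is thus carried by the eigenvalues and the algebraic numbers. This set is countable, so the spectrum is pure point.

Finally, split each eigenspace into the closed span of its finitely supported elements and the orthogonal complement of that span. The first part has a finitely supported orthonormal basis, by Gram–Schmidt. Every element of the second part decays exponentially. ∎

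## 6. Appendix

For $X=\emptyset$, the first lemma is the gluing inequality conjectured by Kozma and Nitzan [KN]. A connection inequality of this kind underlies [O1]. We claim no novelty for the lemma, and include a proof because we need the avoided set $X$. The triangular scheme follows our recollection of the recent work on that conjecture. The resampling chain is due to van den Berg, Häggström and Kahn [BHK].

In the applications, a source set is contracted to one vertex, and prescribed exterior edges are replaced by the connections they induce.

**Lemma A.1.** *Consider independent edges with arbitrary probabilities on a finite graph, and write $C_x$ for the cluster of $x$. Let $F\ge0$ be an increasing function of vertex sets. For any vertex $o$ and any sets $A\neq\emptyset$ and $X$,*
$$\mathbb E[F(C_o);\,o\leftrightarrow A,\ o\nleftrightarrow X]\ge\mathbb P(o\leftrightarrow A,\ o\nleftrightarrow X)\,\min_{a\in A}\mathbb E[F(C_a);\,a\nleftrightarrow X].$$

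*Proof.* We may assume that $\{o\}$, $A$ and $X$ are disjoint and, by continuity, that all edge probabilities are less than one. Write $A=\{a_1,\dots,a_n\}$ and $A_k=X\cup\{a_1,\dots,a_k\}$. Put
$$g_k^F(x)=\mathbb E[F(C_x);\,x\leftrightarrow a_k,\ x\nleftrightarrow A_{k-1}].$$
The matrix $g_k^1(a_j)$ is triangular with positive diagonal. So there are numbers $\alpha_j$ such that $\mathcal L(g)=g(o)-\sum_j\alpha_jg(a_j)$ vanishes on every $g_k^1$. We prove, by downward induction on $k$, that $\mathcal L(g_k^F)\ge0$ whenever $F$ is increasing on the sets disjoint from $A_{k-1}$.

Let $K=C_{a_k}$, let $S$ be the union of the clusters meeting $A_{k-1}$, and let $\mathcal D=\{a_k\notin S\}$. Write $K^V$ and $S^V$ for these sets after the vertices of $V$ are deleted, and put $f(V)=\mathbb EF(K^V)$. On $\mathcal D$, define $TF(K)=\mathbb E[f(S)\mid K]$.

Both $f(V)$ and $S^V$ decrease with $V$, so $TF$ is increasing. The operator $T$ describes resampling $S$ and then $K$. From any state, $S=A_{k-1}$ has positive probability. Hence $T^lF$ converges to a constant.

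On $\mathcal D$, the variable $F(K)-f(S)$ has mean zero given $S$. Therefore
$$g_k^F(x)-g_k^{TF}(x)=\mathbb E[f(S)-F(K);\,\mathcal D,\ x\notin K\cup S]=\mathbb E[J(C_x);\,x\nleftrightarrow A_k],$$
where conditioning on $C_x=C$ gives
$$J(C)=\mathbb E[f(S^C)-F(K^C);\,a_k\notin S^C]=\mathbb E[F(K^{S^C})-F(K^C);\,a_k\notin S^C].$$
The second equality holds because $S^C$ is determined by the edges touching it.

On the last event, $K^C\subset K^{S^C}$. As $C$ increases, this event and $K^{S^C}$ increase, while $K^C$ decreases. So $J$ is nonnegative and increasing. Moreover,
$$\mathbb E[J(C_x);\,x\nleftrightarrow A_k]=\sum_{l>k}g_l^J(x)+\mathbb E[J(C_x);\,x\nleftrightarrow A_n].$$
The final term is nonnegative and vanishes on $A$. By induction, $\mathcal L(g_k^F)\ge\mathcal L(g_k^{TF})$. Iterating gives $\mathcal L(g_k^F)\ge0$.

Taking $F(K)=1\{|K|\ge2\}$ shows that $\alpha_k\ge0$. Summing over $k$ gives
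$$\mathbb E[F(C_o);\,o\leftrightarrow A,\ o\nleftrightarrow X]\ge\sum_j\alpha_j\,\mathbb E[F(C_{a_j});\,a_j\nleftrightarrow X].$$
Equality holds for $F=1$, so $\sum_j\alpha_j\ge\mathbb P(o\leftrightarrow A,\ o\nleftrightarrow X)$. ∎

The second lemma is a consequence of Shearer's entropy inequality.

**Lemma A.2.** *Let $\omega$ have independent coordinates, and fix finitely many disjoint blocks of them. Let $W$ contain each block with probability $\sigma$, independently of the other blocks and of $\omega$. Let $Y=Y(\omega)$ take at most $M$ values. For each value $y$, let the event $\mathcal E_y$ depend only on $W$, on $\omega_W$, and possibly on one further block $\beta_y$.*

*Keep $Y$ fixed, and replace $\omega$ outside $\beta_Y$ by an independent copy. Then the probability of $\mathcal E_Y$ changes by at most $\sqrt{\sigma\log M}$.*

*Proof.* Let $\nu$ be any law, and let $D$ denote relative entropy with respect to the product measure. Expand $D(\nu_W)$ by the chain rule. By convexity, each term can only increase if we condition on all earlier blocks. Averaging over $W$ gives $\mathbb E\,D(\nu_W)\le\sigma D(\nu)$.

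Apply this to the law of $\omega$ outside $\beta_y$, given $Y=y$ and $\omega_{\beta_y}$. The average relative entropy of these laws is at most the entropy of $Y$, and hence at most $\log M$. The inequalities of Pinsker and Jensen complete the proof. ∎
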